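\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{disclaimer}[thm]{Disclaimer}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\ind}{\operatorname{ind}}

\title{Algebraic torsion of every order in every almost contact class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every almost contact structure on a closed manifold of dimension at least five is homotopic, for each $k\geq 0$, to a contact structure whose algebraic planar torsion is exactly $k$. Granted the foundations of symplectic field theory, its algebraic torsion is also exactly $k$. In particular, every such homotopy class contains tight contact structures, and infinitely many that are tight and not fillable.
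\end{abstract}

\tableofcontents

\section{Introduction}

Algebraic torsion \cite{LW} measures how far a contact manifold is from being fillable. In this paper we ask which values it takes on a \emph{given} manifold of dimension at least five, within a \emph{given} homotopy class of almost contact structures. We find that every finite value occurs.

The first computations in these dimensions are due to Moreno \cite{Mo}. For each $k\geq1$ he constructed contact structures with non-zero torsion at most $k$ on certain products $Y\times\Sigma$, where $Y$ carries a Liouville pair and $\Sigma$ is a surface. He also proved that Giroux torsion, as defined in \cite{MNW}, implies $1$-torsion. Moreno and Zhou \cite{MZ} then introduced a genus zero variant, algebraic planar torsion. Zhou \cite{Zh} proved that each odd dimension $\geq 5$ contains infinitely many contact manifolds of planar torsion exactly $k$, and the same for algebraic torsion if full SFT is well defined. This was conjectured in \cite{LW}.

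Less was known when the manifold is prescribed. Bowden, Gironella, Moreno and Zhou \cite{BGMZ} found tight non-fillable contact structures on spheres. By \cite{Zh}, these have planar torsion $1$ in dimension $\geq7$, and finite non-zero planar torsion on $S^5$. It is also shown there that an almost contact class contains a tight structure of finite planar torsion, \emph{provided that it contains some tight structure}. We remove this hypothesis and prescribe the order.

The proof has two parts. For the upper bound we build a spinal open book, in the sense of \cite{LVHMW}, out of a planar surface and a Brieskorn Milnor fibre. It becomes a homotopy sphere after subcritical surgeries, and a semipositive exact $2$-form keeps the relevant holomorphic curves away from the surgery region. The element whose differential we compute, and the page-like curves that it counts, are modelled on \cite{Wen2,LW,Mo}. For the lower bound we apply Giroux's open book theorem to a contact manifold, then to the binding, then to the binding of the binding, and so on, each time replacing the disc normal to the binding by a more complicated surface. The result is hypertight, and it is bordant to the original manifold in a strong enough sense that the surgery theory of Bowden, Crowley and Stipsicz \cite{BCS} leads back. Spinal open books over planar surfaces also appear in \cite{MZ,Zh}, and the strategy of reaching a sphere by contact surgery while retaining tightness is that of \cite{BGMZ}.

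\subparagraph*{On the invariants.} Let $\lambda$ be a non-degenerate contact form, $V$ the graded $\Q$-vector space with a generator $q_\gamma$ for each good closed Reeb orbit, and $\mathcal A=SV$ its symmetric algebra. The SFT differential $\DD$ on $\mathcal A[[\hbar]]$ counts connected curves of index $1$ in the symplectization. A curve of genus $g$ with $r$ positive ends acts as $\hbar^{g+r-1}$ times a differential operator of order $r$. The \emph{algebraic torsion} $AT$ is the least $k$ for which $\hbar^k$ is exact.

The planar version uses the complexes $E^lV=\bigoplus_{i=1}^lS^i(SV)$. Their differential $\widehat p$ attaches a connected genus zero curve with $r$ positive ends to generators in $r$ different factors, and merges those factors. The \emph{algebraic planar torsion} $APT$ is the least $k$ for which $1\in E^1V$ is exact in $E^{k+1}V$. Either invariant is $\infty$ if there is no such $k$. Both vanish on overtwisted manifolds, both are infinite on strongly fillable ones, and Giroux torsion forces both to be at most $1$ \cite{LW,Mo,MZ}.

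\subparagraph*{Statement of results.}

\begin{thm}\label{main}
Let $(M,\zeta)$ be a closed connected almost contact manifold of dimension $2n+1\geq5$. For every $k\in\Z^{\geq0}\cup\{\infty\}$ there is a contact structure $\xi_k$ on $M$, homotopic to $\zeta$, with
$$APT(M,\xi_k)=k.$$
If $k$ is finite, or if $c_1(\zeta)$ is torsion, then also $AT(M,\xi_k)=k$.
\end{thm}

The statement fails in dimension three, already for $S^3$. Taking all finite $k\geq2$, we obtain:

\begin{cor}\label{cor}
Every almost contact structure on a closed connected manifold of dimension at least five is homotopic to infinitely many pairwise non-contactomorphic contact structures that are tight, are not strongly fillable, and have no Giroux torsion.
\end{cor}

These structures are not weakly fillable either (Remark \ref{twisted}). To our knowledge, even the existence of one tight structure in every almost contact class is new. It comes from the following result, whose proof uses no holomorphic curves. Recall that a contact manifold is \emph{hypertight} if some contact form has no contractible Reeb orbit.

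\begin{thm}\label{hyper}
For $(M,\zeta)$ as in Theorem \ref{main}, there is a Weinstein cobordism whose concave boundary is hypertight and whose convex boundary is $M$, with a contact structure homotopic to $\zeta$.
\end{thm}

We leave open the value $AT=\infty$ when $c_1(\zeta)$ is not torsion. We also do not determine the torsion of the particular manifolds $Y\times\Sigma$ of \cite{Mo}.

\begin{disclaimer}\label{disc}
We use the following properties of the virtual counts.
\begin{itemize}
\item[(S1)] They define a differential. The count of a compactified moduli space vanishes if the space is empty or its index is not $1$. It is the signed count if the space consists of regular curves.
\item[(S2)] A Liouville cobordism induces a chain map from the complex of its convex end to that of its concave end. This map fixes $1$, does not increase action, and is $\Q[[\hbar]]$-linear, respectively preserves each $E^lV$.
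\end{itemize}
In genus zero these are established in \cite{MZ}. Hence the statements on $APT$, Corollary \ref{cor} and Theorem \ref{hyper} need no assumption on foundations. The statements on $AT$ assume (S1) and (S2) in all genera, as is customary \cite{LW,Mo,Zh}. For $AT$ in dimension $7$, and only there, we also assume that counts are local:
\begin{itemize}
\item[(S3)] Suppose that open subsets of two contact manifolds are identified, together with $J$ and, up to a constant factor, the contact form. If they contain all buildings with given ends and genus, then any perturbation on one side can be matched on the other, so that the counts agree.
\end{itemize}
\end{disclaimer}

\section*{Guide to the document}

Section \ref{upper} constructs the model and proves the upper bound, Theorem \ref{domain}. Section \ref{lower} deals with lower bounds and ends with the proofs of Theorems \ref{hyper} and \ref{main}.

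\paragraph*{Basic notions.} Contact structures are co-oriented, and $R_\lambda$ is the Reeb field of $\lambda$. A cobordism \emph{from $M_-$ to $M_+$} has $M_-$ as its concave boundary. We write $x$ for the $\R$-coordinate on $\R\times M$. Almost complex structures are $\R$-invariant, send $\partial_x$ to $R_\lambda$, and restrict to $d\lambda$-compatible structures on $\xi$. A $2$-form is \emph{semipositive} if it is non-negative on complex lines.

A \emph{curve} is a connected, non-constant, asymptotically cylindrical holomorphic curve $u:\dot C\to\R\times M$. Its energy $\int u^*d\lambda$ is the action of its positive ends minus that of its negative ends. If $u^*d\lambda$ vanishes on an open set, then $u$ covers a trivial cylinder. In dimension $2n+1$,
\begin{equation}\label{index}
\ind u=(n-2)\chi(\dot C)+2c_1(u^*\xi)+\sum_{\text{positive}}\mu_{CZ}-\sum_{\text{negative}}\mu_{CZ}.
\end{equation}
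If $c_1(\xi)$ is torsion, we compute the terms with a trivialization of a power of $\det\xi$, so that the Chern term vanishes. Every closed orbit, degenerate or not, then has a mean index $\widehat\mu$. It depends continuously on the linearized flow, and $|\mu_{CZ}-\widehat\mu|\leq n$.

\section{Algebraic torsion computations}\label{upper}

Throughout this section $n\geq2$ and $m\geq1$ are fixed. We will take $m=k+1$. The case $m=1$ is needed once, as an auxiliary model.

\subsection{Construction of the model contact manifolds}

\paragraph*{The planar surface.} Let $(\Sigma,j,\psi)$ be a Stein structure on the sphere with $m$ holes. Thus $\sigma=-d\psi\circ j$ satisfies $d\sigma>0$. We arrange that near each boundary circle there is a holomorphic coordinate $s+\mathrm i\theta$, with $s\leq0$ and $\theta\in\R/2\pi\Z$, in which $\psi$ depends only on $s$. Near the $i$-th circle, $\sigma=b_i(s)d\theta$ with $b_i=\psi'$. We scale $\psi$ so that $b_i(0)\geq2$.

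Let $\widehat\Sigma$ be obtained by attaching ends $\{s\geq0\}$. Choose a function $a(s)$, and extend the $b_i$, so that
\begin{itemize}
\item $a=1$ for $s\leq0$, $\;a'<0$ for $s>0$, and $a=\frac12e^{2-s}$ for $s\geq2$;
\item $b_i'>0$ for $s<1$, $\;b_i'(1)=0>b_i''(1)$, $\;a'\leq b_i'<0$ for $s>1$, and $b_i'=a'$ for $s\geq2$.
\end{itemize}
We often drop the index of $b_i$. We have $b>a$, and hence $\Delta:=ab'-a'b>0$. For $s\geq2$ we have $b_i=K_i+a$ with a constant $K_i>0$. Put
$$T_i=2\pi b_i(1),\qquad A=1+T_1+\dots+T_m.$$

By lengthening the $m$-th collar of $\Sigma$ before choosing $b_m$, we make the area of $\Sigma$ as large as we like without changing $T_1,\dots,T_{m-1}$. We can then choose a compact subsurface $\Sigma_0\subset\operatorname{int}\Sigma$ whose complement in $\operatorname{int}\Sigma$ consists of annuli $Z_1,\dots,Z_m$, with $Z_i$ adjacent to the $i$-th boundary circle, such that
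\begin{equation}\label{area}
\int_{Z_i}d\sigma>1+T_1+\dots+T_{m-1}\qquad\text{for }i<m.
\end{equation}

\paragraph*{The Milnor fibre.} Next choose pairwise coprime integers $p_0,\dots,p_n$ whose minimum $p$ is very large. Let
$$B=\Big\{\sum z_l^{p_l}=0\Big\}\cap S^{2n+1},\qquad \alpha=\sum p_l\,(x_ldy_l-y_ldx_l)|_B.$$
The Reeb field $R$ of $\alpha$ has flow $\Psi^t(z)=(e^{\mathrm it/p_l}z_l)_l$, and its periods are at least $2\pi p$.

Let $(F,\lambda_F)$ be the Milnor fibre. We realize it as the subset $\sum z_l^{p_l}=c(|z|)$ of the unit ball, where $c$ is a small cutoff function, constant and positive near $0$ and zero near $1$. We scale $\lambda_F$ so that it restricts to $\frac12\alpha$ on $\partial F=B$. The map $\phi(z)=(e^{2\pi \mathrm i/p_l}z_l)_l$ preserves $(F,\lambda_F)$, and equals $\Psi^{2\pi}$ on the Liouville collar $(B\times(0,\frac12],a\alpha)$. Since $0\notin F$, it has no periodic point of period less than $p$.

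We recall from \cite{Mi} that $F$ is a wedge of $n$-spheres up to homotopy, that $\phi_*-1$ is invertible on $H_n(F;\Z)$, and that $B$ is an integral homology sphere, simply connected if $n\geq3$.

\paragraph*{The contact form.} On $B\times\widehat\Sigma$ define
$$\lambda=\alpha+\sigma\quad\text{over }\Sigma,\qquad\lambda=a\alpha+b_i\,d\theta\quad\text{over the $i$-th end.}$$
This is a contact form, with $R_\lambda=R$ over $\Sigma$ and $R_\lambda=(b'R-a'\partial_\theta)/\Delta$ over the ends. Let $P_i$ be the quotient of $F\times\R$ by $(w,\theta)\mapsto(\phi(w),\theta+2\pi)$, with contact form $\lambda_F+K_id\theta$. The map
$$(y,s,\theta)\mapsto(\Psi^\theta(y),a(s),\theta)$$
embeds $B\times[2,\infty)\times S^1$ in $P_i$, and pulls this form back to $a\alpha+(K_i+a)d\theta=\lambda$. Gluing in $P_1,\dots,P_m$ gives a closed contact manifold $(M_0,\lambda)$. Let $\widehat P_i\supset P_i$ be the closure of the $i$-th component of $M_0\setminus(B\times\Sigma)$. It contains a family of closed orbits of action $T_i$,
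$$\gamma_{i,y}=\{y\}\times\{s=1\}\times S^1,\qquad y\in B.$$

\begin{lemma}\label{orbits}
For $p$ sufficiently large:
\begin{enumerate}
\item $\pi_1(M_0)\cong\pi_1(\Sigma)$, and $H_l(M_0;\Z)=0$ for $2\leq l\leq n$.
\item The closed orbits of action at most $A$ are covers of the $\gamma_{i,y}$, and they are Morse--Bott.
\item In any null-homologous collection of fewer than $m$ closed orbits, every orbit has $\widehat\mu\leq-2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $F$ is simply connected, the first claim follows from van Kampen's theorem. By the Wang sequence, $P_i\to S^1$ is a homology equivalence. As $B$ is a homology sphere, the second claim follows from Mayer--Vietoris.

(2) A closed orbit in $P_i$ has action at least $2\pi K_ip$. Elsewhere, the $R$-component of $R_\lambda$ is bounded independently of $p$ and vanishes only at $s=1$. A closed orbit on which it is non-zero projects onto a closed orbit of $R$, so its action exceeds $A$ for large $p$. The Morse--Bott property follows from $b''(1)\neq0$.

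(3) Outside $B\times\Sigma$ we have $d\theta(R_\lambda)>0$. An orbit there represents a positive multiple of a boundary class in $H_1(\Sigma)=\Z^m/(1,\dots,1)$. Fewer than $m$ such classes cannot sum to zero, so all orbits of the collection lie in $B\times\Sigma$. Each of them is $\gamma\times\{z\}$, where $\gamma$ is an orbit of $R$ of some period $2\pi\tau\geq2\pi p$, and the linearized flow is the identity on $T_z\Sigma$. The flow $\Psi^t$ is linear on $\C^{n+1}$ and acts by $e^{\mathrm it}$ on the normal line of the hypersurface. Since $H^1(B)=0$, this gives
$$\widehat\mu=2\tau\Big(\sum_l\frac1{p_l}-1\Big)\leq-p\leq-2n.\qedhere$$
\end{proof}

\paragraph*{The torsion domain.} A free orbit of the circle action on $B$ has a neighbourhood
$$\mathcal U=(\R/2\pi p_0\cdots p_n\Z)\times\mathbb D,\qquad\alpha=dt+\lambda_{st},$$
where $\mathbb D\subset\C^{n-1}$ is a small ball and $\lambda_{st}$ is the radial Liouville form. Fix a smaller closed ball $\mathbb D'$, and define
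$$\mathcal B=[-1,1]\times\mathbb D'\times\Sigma_0\subset B\times\Sigma,\qquad N=M_0\setminus\operatorname{int}\mathcal B.$$

\begin{thm}\label{domain}
Let $m\geq2$. If a closed contact manifold $M$ contains a neighbourhood of $N$ in $M_0$, then $APT(M)\leq m-1$ and $AT(M)\leq m-1$.
\end{thm}

\begin{lemma}\label{sphere}
Contact surgeries on $m-1$ isotropic circles in $\operatorname{int}\mathcal B$ turn $M_0$ into a homotopy sphere $S$.
\end{lemma}

\begin{proof}
The inclusion of $\mathcal B$ in $M_0$ is an isomorphism on $\pi_1$, which is free of rank $m-1$. Represent a basis by disjoint isotropic circles in $\operatorname{int}\mathcal B$, and attach Weinstein $2$-handles. The result $S$ is simply connected. The circles form a basis of $H_1(M_0)$, so the trace has the homology of $M_0$ in degrees $\geq2$. It has the homology of $S$ in degrees less than $2n-1$. By Lemma \ref{orbits}(1), $S$ is $n$-connected.
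\end{proof}

The rest of the section proves Theorem \ref{domain}. Extend $\lambda|_N$ to a contact form $\lambda$ on $M$. A Reeb trajectory that meets $\partial N$ runs along the $t$-circle for time at least $2\pi p_0\cdots p_n-2>A$. So every closed orbit of action at most $A$ either covers some $\gamma_{i,y}$ or lies in $M\setminus N$. By choosing the extension generically, we make the latter orbits non-degenerate.

\subsection{Compatible almost complex structure}

Let $J_B$ be an $R$-invariant compatible complex structure on $\xi_B=\ker\alpha$ that lifts the standard one over $\mathbb D$. Choose a function $G$ on $\widehat\Sigma$ that equals $e^{-\psi}$ on $\Sigma$. On each end we require it to depend only on $s$, with
$$G'<0,\qquad G(1)=0,\qquad G'=bG\ \text{ for }s\geq2.$$
Then $\kappa=-G'b'/(Gb\Delta)$ is smooth and positive. It equals $1$ for $s\leq0$, and $1/K_i$ for $s\geq2$.

Over $\Sigma$, the contact structure is the sum of $\xi_B$ and a lift of $T\Sigma$, and we set $J=J_B\oplus j$. Over the ends it is $\xi_B\oplus\langle\partial_s,v\rangle$, where $v=a\partial_\theta-bR$, and we set
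$$J|_{\xi_B}=J_B,\qquad J\partial_s=\kappa v.$$
We use these formulas on $N$ up to a large value of $s$, beyond the support of the cutoff $\chi_2$ below. Elsewhere $J$ is arbitrary. Over $\Sigma$ the projection to $\Sigma$ is holomorphic, and both $d\alpha$ and $d\sigma$ are semipositive.

Fix a point $y_0\in B\setminus\overline{\mathcal U}$, and let $O$ be its Reeb orbit.

\begin{lemma}\label{beta}
There are a $1$-form $\beta$ on $M$ and a number $s_*>2$ with the following properties.
\begin{enumerate}
\item $d\beta$ is semipositive, and $\beta$ has period zero on every closed orbit of action at most $A$.
\item Near $O\times(\widehat\Sigma\cap\{s\leq s_*\})$, where $\Sigma$ is included, $d\beta$ dominates a positive multiple of $d\alpha$.
\item Near $O\times\{s=s_*\}$, it dominates a positive multiple of $d\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_1(|w|^2)$ be a non-decreasing radial function on $\mathbb D$ that vanishes near $\mathbb D'$ and equals $1$ near $\partial\mathbb D$. Set $\widetilde\alpha=dt+\chi_1\lambda_{st}$ on $\mathcal U$, and $\widetilde\alpha=\alpha$ elsewhere. Then
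$$d\widetilde\alpha=\chi_1d\lambda_{st}+\chi_1'\,d|w|^2\wedge\lambda_{st}$$
on $\mathcal U$, which is semipositive. Moreover $\widetilde\alpha=-d\ell\circ J_B$ on $\xi_B$, where $\ell(|w|^2)$ is supported in $\mathcal U$ and $\ell'=(\chi_1-1)/4$.

On $\{s\geq2\}$ put $\rho=\log a+\ell$. We claim that
$$-d\rho\circ J=\widetilde\alpha+d\theta.$$
This holds on $\xi_B$ by the choice of $\ell$. Both sides vanish on $\partial_x$, on $\partial_s$ and on $R_\lambda=(\partial_\theta-R)/K_i$. Both take the value $-K_i$ on $v$. This proves the claim.

Choose a non-decreasing function $\chi_2$ such that $\chi_2(\rho)$ equals $1$ near $s=2$ and $0$ for large $s$. On $N$ define
$$\beta=\widetilde\alpha\quad\text{over $\Sigma$ and for }s\leq2,\qquad\beta=\chi_2(\rho)(\widetilde\alpha+d\theta)-d\theta\quad\text{on }P_i.$$
On $P_i$ we get $d\beta=\chi_2\,d\widetilde\alpha+\chi_2'\,d\rho\wedge(-d\rho\circ J)$, which is semipositive. Near $\partial N$ we have $\beta=dt$. We extend $t$ to a function on $M\setminus N$ and put $\beta=dt$ there. This gives (1). Near $O$ we have $\ell=0$ and $\widetilde\alpha=\alpha$. So (2) and (3) hold for any $s_*$ such that $\chi_2$ and $\chi_2'$ are both positive at $\log a(s_*)$.
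\end{proof}

\subsection{Finite energy foliation}

Let $X=e^xG$, and let $y$ denote the projection to $B$. We work in the region where $J$ is given by the formulas above.

\begin{lemma}\label{foliation}
The fibres of $(X,y)$ are holomorphic, and $dX\wedge\alpha$ is semipositive. A complex line that is tangent to the preimage of $O$, and on which $dX\wedge\alpha$ vanishes, is tangent to a fibre.
\end{lemma}

\begin{proof}
Over $\Sigma$ the fibres are the graphs $x=\psi+\text{const}$, which are holomorphic because $\sigma=-d\psi\circ j$. There $dX(-JR)=X>0$. Over the ends, $\partial_\theta=bR_\lambda+\frac{b'}\Delta v$ and $R=aR_\lambda+\frac{a'}\Delta v$. Therefore
$$J\partial_\theta=-b\,\partial_x-\frac{b'}{\kappa\Delta}\partial_s,\qquad JR=-a\,\partial_x-\frac{a'}{\kappa\Delta}\partial_s.$$
The definition of $\kappa$ now gives $dX(J\partial_\theta)=0$ and $dX(-JR)=e^xG\Delta/b'>0$. So the fibres are holomorphic. The kernel of $dX\wedge\alpha$ is the sum of their tangent line and $\xi_B$, and the form is positive on the complex line spanned by $R$.
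\end{proof}

The fibres with $X=0$ are the trivial cylinders over the $\gamma_{i,y}$. A fibre with $X>0$ is a graph over $\Sigma\cup\{s<1\}$. It is an embedded sphere with $m$ positive ends, at $\gamma_{1,y},\dots,\gamma_{m,y}$, and no negative ends. Let $u_0$ be the fibre over $(1,y_0)$.

\subsection{Uniqueness in the Morse--Bott case}

Call a curve \emph{admissible} if its positive ends are simple orbits $\gamma_{i,y_i}$, one for each $i$ in a non-empty set $I\subset\{1,\dots,m\}$, and if $y_m=y_0$ whenever $m\in I$. Its negative ends then have total action less than $A$.

\begin{lemma}\label{degree}
If $u$ is admissible and $m\notin I$, then $I=\{i\}$ for some $i$, and $u$ lies over $\widehat P_i$. It has exactly one negative end, at a simple orbit $\gamma_{i,y}$.
\end{lemma}

\begin{proof}
Over $Z_i$, the projection of $u$ to $\Sigma$ is proper and holomorphic. It is nowhere locally constant, since otherwise $u$ would lie in a single fibre. So it has a degree $d_i\geq0$, which is zero only if $u$ misses $B\times Z_i$.

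Let $\nu_i$ be the total multiplicity of the negative ends in $\widehat P_i$. The closed form $d\theta$ extends over $\widehat P_i\cup(B\times Z_i)$. By Stokes' theorem, $d_i=1-\nu_i$ for $i\in I$ and $d_i=-\nu_i$ otherwise. In particular $d_m=0$. The energy of $u$ is at least $d_i\int_{Z_i}d\sigma$ and at most $\sum_{l<m}T_l$, so \eqref{area} gives $d_i=0$ for $i<m$ as well. Since $u$ is connected, it lies over a single $\widehat P_i$, and $\nu_i=1$.
\end{proof}

\begin{prop}\label{MB}
An admissible curve is a trivial cylinder or a translate of $u_0$.
\end{prop}

\begin{proof}
If $m\notin I$, the energy vanishes by Lemma \ref{degree}, and $u$ is a trivial cylinder. Suppose that $m\in I$ and that $u$ is not a trivial cylinder. By Lemma \ref{beta}(1) and Stokes' theorem, $u^*d\beta\equiv0$.

Let $\mathcal L=\R\times O\times(\widehat\Sigma\cap\{s<s_*\})$. By Lemma \ref{beta}(2), $u^*d\alpha=0$ wherever $u$ is near $\overline{\mathcal L}$. There, the projection of $u$ to $B$ is tangent to $R$. Hence $u^{-1}(\mathcal L)$ is open, and it contains a neighbourhood of the puncture at $\gamma_{m,y_0}$. By Lemma \ref{beta}(3), $u$ does not meet $\overline{\mathcal L}\setminus\mathcal L$, as otherwise $u^*d\lambda$ would vanish on an open set. So $u^{-1}(\mathcal L)$ is also closed, and $u$ lies in $\mathcal L$.

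On $\mathcal L$ the form $\alpha$ is closed, so
$$d(\arctan(X)\,\alpha)=\frac{dX\wedge\alpha}{1+X^2}.$$
All ends of $u$ cover orbits $\gamma_{i,y}$, along which $\alpha$ vanishes. Hence this form integrates to zero over $u$. By Lemma \ref{foliation}, $u$ lies in a fibre of $(X,y)$, with $y=y_0$. Being proper, it covers a component of that fibre. Components with $X<0$ reach $s=s_*$, and those with $X=0$ are trivial cylinders. So $X>0$, and the covering has degree one because the end at $\gamma_{m,y_0}$ is simple.
\end{proof}

\subsection{Index computation and Fredholm regularity}

Let $\LL_0$ be the normal Cauchy--Riemann operator of $u_0$. At each puncture, the kernel of its asymptotic operator is $T_{y_0}B$. Fix $\delta>0$ smaller than half the absolute value of every non-zero eigenvalue. We let $\LL_0$ act from $W^{1,4}$ to $L^4$, with exponential weights that allow growth at rate $\delta$ at the punctures $i<m$ and impose decay at rate $\delta$ at the puncture $m$.

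\begin{lemma}\label{regular}
The operator $\LL_0$ is surjective, and its kernel is spanned by $\R$-translation.
\end{lemma}

\begin{proof}
Trivialize the normal bundle by $(dX,dy)$, and write a section as $\eta=(\eta_X,\eta_R,\eta_\xi)$, with $\eta_R=\alpha(dy(\eta))$ and $\eta_\xi\in(\xi_B)_{y_0}$. Constant sections are variations through fibres, so they solve $\LL_0\eta=0$. The equation is therefore $d\eta+J_z\,d\eta\circ j=0$. Here $J_z$ is the sum of $J_B$ and a domain-dependent, positively oriented complex structure on the $(\eta_X,\eta_R)$-plane.

A solution in the weighted space converges exponentially at each puncture to a vector in $T_{y_0}B$. This vector is zero at the puncture $m$. So $\eta_\xi$ is a bounded holomorphic function that vanishes at a puncture, and $\eta_\xi=0$. The form $d\eta_X\wedge d\eta_R$ is non-negative. Stokes' theorem for $\arctan(\eta_X)\,d\eta_R$ shows that it vanishes, so $\eta_X$ and $\eta_R$ are constant, and $\eta_R=0$. The kernel is thus one-dimensional.

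The asymptotic operators do not depend on $\theta$, and they have $2n$ independent constant modes. Of these, $2n-1$ form the kernel. The last one, $\partial_s$, decays, because $u_0$ itself approaches $s=1$ along it. At a puncture $i<m$ the weight admits all $2n$ modes, and the Conley--Zehnder index is $n$. At the puncture $m$ it admits only one, and the index is $n-(2n-1)$. By Riemann--Roch,
$$\ind\LL_0=n(2-m)+(m-1)n+(1-n)=1.$$
So the cokernel is zero.
\end{proof}

\subsection{From Morse--Bott to Morse}

Choose a Morse--Smale function $H$ on $B$ with exactly one local minimum and one local maximum. We place the maximum at $y_0$ and normalize so that $H(y_0)=0$. For $n\geq3$, $B$ is a homotopy sphere of dimension at least $5$, and we take $H$ with no other critical point. Put $H_i=H$ for $i<m$ and $H_m=-H$.

Let $\varrho(s)$ be a cutoff supported near $s=1$ and equal to $1$ on a smaller neighbourhood. Define
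$$\lambda_\epsilon=(1+\epsilon\varrho H_i)\lambda$$
near the $i$-th family, and $\lambda_\epsilon=\lambda$ elsewhere. Let $J_\epsilon$ agree with $J$ on $\xi$. The perturbation vanishes to first order along $u_0$, so $u_0$ is $J_\epsilon$-holomorphic.

We use the following facts from \cite{Bo} and \cite[\S11.2]{BEHWZ}. For small $\epsilon>0$, the orbits of action at most $A$ are non-degenerate. They are those in $M\setminus N$ and covers of the $\gamma_{i,y}$, where $y$ is a critical point of $H_i$. Up to an additive constant, $\mu_{CZ}(\gamma_{i,y})$ is the Morse index $\ind_y H_i$. As $\epsilon\to0$, a sequence of $J_\epsilon$-curves with fixed ends and genus subconverges to a \emph{cascade}. This is a connected building of possibly nodal $J$-curves, whose ends are joined to each other, and to the original asymptotic orbits, by descending gradient lines of the $H_i$.

\begin{prop}\label{morse}
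Fix $g_0\geq0$. For small $\epsilon>0$, an admissible $J_\epsilon$-curve $u$ of genus at most $g_0$ satisfies one of the following.
\begin{itemize}
\item[(a)] $I=\{i\}$, the curve lies over $\widehat P_i$, and it has one negative end, at a simple orbit $\gamma_{i,y}$. If $i=m$, it is a trivial cylinder.
\item[(b)] $I=\{1,\dots,m\}$, all $y_i$ equal $y_0$, there are no negative ends, and the curve lies over $N$.
\end{itemize}
In genus zero, the curves of type (b) are the translates of $u_0$, and they are regular of index $1$.
\end{prop}

\begin{proof}
The proof of Lemma \ref{degree} applies unchanged to $\lambda_\epsilon$, and settles the case $m\notin I$. So consider a sequence $u_\epsilon$ with $m\in I$ and $\epsilon\to0$, and its limiting cascade.

As $y_0$ is the minimum of $H_m$, descending gradient lines from it are constant. Applying Proposition \ref{MB} from the top down, we find that every non-constant component is admissible, and is a trivial cylinder or a translate of $u_0$. If $u_0$ does not occur, connectedness gives $I=\{m\}$ and a single negative end, at $\gamma_{m,y_0}$. Then $u_\epsilon$ has energy zero and is a trivial cylinder. If $u_0$ occurs, then $I=\{1,\dots,m\}$ and there are no negative ends. For $i<m$, a gradient line descends from $y_i$ to $y_0$. Since $y_0$ is the maximum of $H_i$, this line is constant. This gives (b).

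Let $\LL_\epsilon$ be the normal operator of $u_0$ for $J_\epsilon$. On the weighted spaces, $\|\LL_\epsilon-\LL_0\|=O(\epsilon)$, so $\LL_\epsilon$ is surjective of index $1$. The kernel of each asymptotic operator splits into eigenvalues of size $O(\epsilon)$, governed by the Hessian of $H_i$. They give decaying modes at a maximum and growing modes at a minimum. Our weights therefore admit exactly the decaying modes, and removing the weights changes neither kernel nor cokernel. Since $u_0$ is immersed, it is regular of index $1$ \cite{Wen1}.

Now let $u_\epsilon$ be of type (b) and genus zero. The limit is $u_0$ and all gradient lines are constant, so the convergence is uniform along the ends. After a translation, $u_\epsilon$ is thus the graph of a normal section $\eta$ over $u_0$, with $\|\eta\|_{C^1}\to0$. We can choose the translation so that $\eta_X(z_*)=0$ at a fixed point $z_*\in\Sigma$.

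The section $\eta$ lies in the weighted space. Indeed, it is bounded, and at the puncture $m$ both curves approach their orbit along decaying modes \cite{Sie}, whose rates exceed $\delta$. The Cauchy--Riemann equation gives the pointwise bound
$$|\LL_0\eta|\leq C(\epsilon+\|\eta\|_{C^1})(|\eta|+|\nabla\eta|).$$
By Lemma \ref{regular}, $\LL_0$ is an isomorphism on the subspace $\{\eta_X(z_*)=0\}$. Hence $\eta=0$ for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{domain}}

Fix $g_0\geq m+1$ and a small $\epsilon$. A further $C^\infty$-small perturbation makes all orbits non-degenerate. By SFT compactness and the implicit function theorem, it does not affect what follows. All computations with $\DD$ are modulo $\hbar^{g_0+1}$.

Put $e_i=\gamma_{i,y_0}$ for $i<m$, and $h=\gamma_{m,y_0}$. Consider a connected building of genus at most $g_0$ whose positive ends form a subset of $\{e_1,\dots,e_{m-1},h\}$. Applying Proposition \ref{morse} level by level leaves three possibilities.
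\begin{enumerate}
\item It has one positive end $e_i$ and one negative end $\gamma_{i,y}$, and it lies over $\widehat P_i$.
\item It is the trivial cylinder over $h$ with constant components attached. Then its index is even.
\item It has all $m$ positive ends and no negative end. In genus zero it is $u_0$.
\end{enumerate}
For $Q=q_{e_1}\cdots q_{e_{m-1}}q_h$, property (S1) therefore gives
\begin{equation}\label{DQ}
\DD Q=\hbar^{m-1}c(\hbar)+\sum_{i<m}\pm(\DD q_{e_i})\frac{\partial Q}{\partial q_{e_i}},\qquad c(\hbar)\in\Q[[\hbar]],\quad c(0)=\pm1.
\end{equation}

\medskip\noindent\textbf{Claim.} $\DD q_{e_i}=0$. The genus zero part of this statement uses only genus zero counts.

\medskip
The region $\widehat P_i$ is a homology circle. So by \eqref{index}, a building in it of genus $g$ from $\gamma_{i,y}$ to $\gamma_{i,y'}$ has index
$$\ind_yH-\ind_{y'}H-2g(n-2).$$

Suppose first that $n\geq3$. The only possible term in $\DD q_{e_i}$ comes from the minimum $y_1$ of $H$, and it requires $2n-1-2g(n-2)=1$. This forces $n=3$ and $g=2$. The claim follows for $n\geq4$, and in genus zero for $n=3$.

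For $n=3$ we have $\DD q_{e_i}=c'\hbar^2q_{\gamma_{i,y_1}}$, where $c'$ counts buildings close to gradient lines. To find $c'$, form the closed model $M_0$ with $m=1$, using the same $B$ and the same profile $b_i$. Remove nothing from it, so that Lemma \ref{beta} holds with $\widetilde\alpha=\alpha$. Use $y_1$ as the base point and $H-H(y_1)$ as the perturbing function. Where $\varrho=1$, the two perturbed forms agree up to a constant factor and a change of $\epsilon$. By (S3), the same number $c'$ appears in this model. Write $q_{\max}$ and $q_{\min}$ for its two simple orbits. For action reasons, $\DD q_{\max}=c'\hbar^2q_{\min}$ up to a term in $\Q[[\hbar]]$. Proposition \ref{morse} gives $\DD q_{\min}=\pm1+O(\hbar)$. Thus $\DD^2q_{\max}=0$ implies $c'=0$.

Finally let $n=2$. Let $C_l$ be spanned by the $q_{\gamma_{i,y}}$ with $\ind_yH=l$. By Proposition \ref{morse}(a) and the index formula, $\DD$ maps $C_l[[\hbar]]$ to $C_{l-1}[[\hbar]]$. For small $\epsilon$, the index $1$ cylinders between these orbits are regular and correspond bijectively to gradient lines \cite{Bo}. So the genus zero part of $\DD$ is an integer matrix that reduces modulo $2$ to the Morse differential. Since $B$ is a homology sphere and $H$ has one minimum and one maximum, $C_2\to C_1$ is invertible modulo $2$. Hence $\DD$ is injective on $C_2[[\hbar]]$, and $\DD^2q_{e_i}=0$ gives $\DD q_{e_i}=0$. This proves the claim.

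\medskip
In genus zero we conclude that $\widehat p$ sends the element $q_{e_1}\odot\dots\odot q_{e_{m-1}}\odot q_h$ of $E^mV$ to $\pm1$. Therefore $APT(M)\leq m-1$.

For $AT$, equation \eqref{DQ} shows that, modulo $\hbar^{g_0+1}$, the element $\hbar^{m-1}$ is the differential of an element of action at most $A$. The form used depends on $g_0$. By (S2), we can transport the relation to one fixed non-degenerate form smaller than $\lambda/2$. For that form, the elements of action at most $A$ make up a finitely generated $\Q[[\hbar]]$-module preserved by $\DD$. Its submodules are $\hbar$-adically closed. Letting $g_0\to\infty$, we find that $\hbar^{m-1}$ is exact. \qed

\section{Lower bounds in every almost contact class}\label{lower}

\subsection{A criterion in terms of Reeb orbits}

Collections of orbits are non-empty and may contain repetitions.

\begin{lemma}\label{criterion}
Suppose that there is a Liouville cobordism from $(M_-,\ker\lambda_-)$ to $(M,\xi)$, where $\dim M=2n+1\geq5$. The form $\lambda_-$ may be degenerate.
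\begin{enumerate}
\item Assume that each component of $M_-$ has one of two properties. Either no collection of at most $k$ closed orbits is null-homologous, or $c_1$ is torsion and, for a fixed trivialization, all orbits in such collections have $\widehat\mu\leq-2n$. Then $APT(M,\xi)\geq k$ and $AT(M,\xi)\geq k$.
\item If no collection of closed orbits bounds a map of a sphere with holes into $M_-$, then $APT(M,\xi)=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $1$ is exact in $E^kV$, or that $\hbar^{k-1}$ is exact, for some non-degenerate form on $M$. In the second case, work modulo $\hbar^k$. The primitive then has action less than some $L$. Scale $\lambda_-$ down so that the cobordism map applies to it and to all nearby forms. By (S2), the same relation holds, with action less than $L$, for every non-degenerate form close to $\lambda_-$.

The term $1$, respectively $\hbar^{k-1}$, can only come from connected buildings of index $1$ with no negative ends and at most $k$ positive ends. These ends are null-homologous. If the perturbation is small enough, they are close to closed orbits of $\lambda_-$, with the same homotopy classes and nearly the same mean indices. The first property is then contradicted directly. Under the second, each end has $\mu_{CZ}\leq1-n$, and \eqref{index} bounds the index by $(n-2)+(1-n)<0$. This is again a contradiction.

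(2) Argue in the same way for every $k$. A genus zero building without negative ends would give a sphere with holes bounded by closed orbits.
\end{proof}

\subsection{Iterated spinal open books}

In the rest of the paper, $\Sigma$ is any compact connected oriented surface with non-empty boundary, other than the disc. We fix a base point and a trivialization of $T\Sigma$.

\begin{prop}\label{iterate}
Let $(M,\xi)$ be a closed contact manifold of dimension $2n+1\geq1$. There is a Liouville cobordism $C$ from $(M,\xi)$ to a contact manifold $(M',\ker\lambda')$ with the following properties.
\begin{enumerate}
\item There are a retraction $r:C\to M$ and a stable isomorphism of complex bundles $TC\cong r^*(TC|_M)$ that is the identity over $M$.
\item There are maps $f_0,\dots,f_n:C\to\Sigma$ sending $M$ to the base point. For every closed orbit $\gamma$ of $\lambda'$, some loop $f_l\circ\gamma$ is non-contractible, and the first such loop is freely homotopic to a positive multiple of a boundary circle.
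\item Let a trivialization of a power of $\det\xi$ and a number $\Lambda>0$ be given. If $\Sigma$ has one boundary circle and sufficiently large genus, then every closed orbit of $\lambda'$ has $\widehat\mu\leq-\Lambda$ in the trivialization induced by (1).
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $n$. By Giroux's theorem \cite{Gi,HH}, $(M,\xi)$ is supported by an open book
$$M=F_\phi\cup(B\times\mathbb D).$$
Here $F$ is a Liouville domain with boundary $B$, and $F_\phi\to\partial\mathbb D$ is the mapping torus of a symplectomorphism $\phi$ supported in the interior of $F$. For $n=0$ we take $F$ to be a finite set, $\phi$ the identity and $B$ empty. The argument below then needs no induction hypothesis.

Let $C_B$ be the cobordism from $B$ to $(B',\ker\alpha')$ given by induction. After adding a piece of symplectization, its Liouville form restricts to a constant multiple of $\alpha'$. Put $F'=F\cup C_B$, and extend $\phi$ by the identity. Choose a $1$-form $\eta$ on $F'_\phi$ that is a Liouville form on each fibre, and is pulled back from $F'$ outside the support of $\phi$.

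\emph{The cobordism.} Choose a Liouville form $\sigma$ on $\Sigma$, and identify $\mathbb D$ with a small interior disc whose boundary is positively transverse to the Liouville field. Since $\partial\Sigma\neq\emptyset$, there is a smooth retraction $q:\Sigma\setminus\operatorname{int}\mathbb D\to\partial\mathbb D$. The pulled back bundle $q^*F'_\phi$ contains the product $C_B\times(\Sigma\setminus\operatorname{int}\mathbb D)$. We set
$$C=q^*F'_\phi\ \cup\ (C_B\times\mathbb D),$$
and let $\pi:C\to\Sigma$ be the projection.

For large $K$, the form $\eta+K\pi^*\sigma$ is a Liouville form on $C$. Its Liouville field points outward along $B'\times\Sigma$ and over $\partial\Sigma$. It points inward along $F_\phi\cup(B\times\mathbb D)$, where it induces the Thurston--Winkelnkemper form of the open book. After rounding corners, $C$ is a Liouville cobordism from $(M,\xi)$ to a spinal open book $(M',\lambda')$. (Compare the Liouville connected sum cobordisms of \cite{Av}.)

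The Reeb field of $\lambda'$ is as follows. On $B'\times\Sigma$ it is a multiple of $R_{\alpha'}$. Over $\partial\Sigma$ it is positively transverse to the fibres. On the rounded corners, $\lambda'=a\alpha'+b\,d\theta$ with $a'\leq0\leq b'$, so the Reeb field is a non-negative combination of $R_{\alpha'}$ and $\partial_\theta$. Hence a closed orbit either winds $d\geq1$ times around a boundary circle of $\Sigma$, or is $\gamma'\times\{z\}$ for a closed orbit $\gamma'$ of $\alpha'$.

\emph{Property (1).} The retraction $r_B:C_B\to B$ extends by the identity to a retraction $F'\to F$. This commutes with $\phi$, and so does the stable isomorphism that covers it. Define $r$ to be the composition $q^*F'_\phi\to F'_\phi\to F_\phi$ on the first piece of $C$, and $r_B\times\mathrm{id}$ on the second. As a symplectic bundle, $TC=T^v\oplus\pi^*T\Sigma$, where $T^v$ is the tangent bundle along the fibres. The first summand is stably $r^*(T^v|_M)$, and the second is trivial.

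\emph{Property (2).} Let $f_0$ be $\pi$ followed by a self-map of $\Sigma$ that is homotopic to the identity and collapses $\mathbb D$ to the base point. The $n$ maps $C_B\to\Sigma$ given by induction extend over $F$ as constants. The extensions are $\phi$-invariant, so they define maps $f_1,\dots,f_n$ on $C$. An orbit with $d\geq1$ is detected by $f_0$. For an orbit $\gamma'\times\{z\}$, the loop given by $f_0$ is constant, and the induction hypothesis applies.

\emph{Property (3).} The given trivialization induces one on a power of $\det T^v$, and hence one for $B$, to which we apply induction. This settles the orbits $\gamma'\times\{z\}$.

Choose $q$ to be a diffeomorphism on $\partial\Sigma$. The tangent vector of $\partial\Sigma$ turns $\chi(\Sigma)$ times with respect to the trivialization of $T\Sigma$. So an orbit with $d\geq1$ has mean index $2d\chi(\Sigma)+\widehat\mu^v$, where $\widehat\mu^v$ is the mean index of the linearized flow along the fibres. In $F_\phi$ this flow is the holonomy of $\ker d\eta$, and $\widehat\mu^v\leq cd$ for a constant $c\geq0$ that does not depend on $\Sigma$. In $C_B\times\partial\Sigma$ we have $\widehat\mu^v=0$. On the corner, $\widehat\mu^v$ is zero or the mean index of an orbit of $\alpha'$, since the flow in the remaining directions is a shear. Thus $\widehat\mu\leq d(c+2\chi(\Sigma))$, which is at most $-\Lambda$ for large genus.
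\end{proof}

\begin{cor}\label{choices}
In Proposition \ref{iterate}:
\begin{enumerate}
\item If $\Sigma$ is planar with $k+1\geq2$ boundary circles, then no collection of at most $k$ closed orbits of $\lambda'$ is null-homologous.
\item If $\Sigma$ has positive genus and one boundary circle, then no collection of closed orbits of $\lambda'$ bounds a sphere with holes.
\end{enumerate}
\end{cor}

\begin{proof}
Given a collection, let $l$ be the first index for which $f_l$ sends one of its members to a non-contractible loop. Then $f_l$ sends each member either to a contractible loop or to a positive multiple of a boundary circle.

In case (1), the resulting sum is non-zero in $H_1(\Sigma)=\Z^{k+1}/(1,\dots,1)$. In case (2), a sphere with holes would express the identity of $\pi_1(\Sigma)$ as a non-empty product of conjugates of positive powers of the boundary loop. This is impossible, because free groups are bi-orderable.
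\end{proof}

\subsection{Reversing the cobordism}

The cobordism $C$ points the wrong way for Lemma \ref{criterion}. It can be turned around by the method of \cite{BCS}, and we recall the argument.

\begin{prop}\label{reverse}
In Proposition \ref{iterate}, assume that $M$ is connected and $n\geq2$. Then there is a Weinstein cobordism from $(M',\ker\lambda')$ to $(M,\xi')$, where $\xi'$ is homotopic to $\xi$ as an almost contact structure.
\end{prop}

\begin{proof}
Turn $C$ upside down, and regard it as a stably complex bordism from $M'$ to $M$. By property (1), $r:C\to M$ is a normal map compatible with the stable complex structures. Surgery below the middle dimension in the interior of $C$ makes $r$ an $(n+1)$-connected map \cite[\S2]{BCS}.

Since $r$ is still the identity on $M$, the pair $(C,M)$ is now $n$-connected. As $n\leq\dim C-4$, Wall's theorem \cite{Wa} shows that $C$ is built on $M$ from handles of index at least $n+1$. Dually, it is built on $M'$ from handles of index at most $n+1$.

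The map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected. So the stable complex structure of $C$ comes from an almost complex structure extending the one along $M'$. By Eliashberg's existence theorem \cite{CE}, $C$ has a Weinstein structure in this homotopy class, with concave boundary $(M',\ker\lambda')$.

The contact structure induced on $M$ is stably homotopic to $\xi$. By the same connectivity statement, it differs from $\xi$ by connected sum with a stably trivial almost contact structure on $S^{2n+1}$. Every such structure is represented by a Stein fillable one \cite[Theorem 1.2]{BCS}. Taking the boundary connected sum of $C$ with the filling completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{hyper} and \ref{main}}

By \cite{BEM}, every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. This settles the case $k=0$ of Theorem \ref{main}. It also lets us apply Propositions \ref{iterate} and \ref{reverse} to any almost contact class. Since $\lambda'$ has no contractible orbit, Theorem \ref{hyper} follows.

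\medskip
Let $k=\infty$. Take $\Sigma$ of positive genus with one boundary circle, and let $\xi_\infty$ be given by Proposition \ref{reverse}. Corollary \ref{choices}(2) and Lemma \ref{criterion}(2) give $APT(M,\xi_\infty)=\infty$. If $c_1(\zeta)$ is torsion, take the genus so large that Proposition \ref{iterate}(3) holds with $\Lambda=2n$. Then Lemma \ref{criterion}(1) applies for every finite order, and $AT(M,\xi_\infty)=\infty$.

\medskip
Let $1\leq k<\infty$. Take $m=k+1$ in Section \ref{upper}, and let $S$ be the contact homotopy sphere of Lemma \ref{sphere}. The oppositely oriented manifold $-S$ has an almost contact structure, obtained by reversing the co-orientation, and $S\#(-S)\cong S^{2n+1}$. After changing this structure inside a ball, we may assume that the connected sum is the standard almost contact sphere. Thus $M_1=M\#(-S)$ has an almost contact structure $\zeta_1$ with
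$$S\#(M_1,\zeta_1)\cong(M,\zeta).$$

Apply Propositions \ref{iterate} and \ref{reverse} to $(M_1,\zeta_1)$, with $\Sigma$ planar and having $k+1$ boundary circles. We obtain a contact structure homotopic to $\zeta_1$, and a Weinstein cobordism to it from a manifold $M_1'$ as in Corollary \ref{choices}(1). Define $(M,\xi_k)$ to be the contact connected sum of $S$ and $M_1$, performed at a point of $S\setminus N$. Then $\xi_k$ is homotopic to $\zeta$.

The manifold $(M,\xi_k)$ contains a neighbourhood of $N$. By Theorem \ref{domain}, both invariants are at most $k$. On the other hand, there is a Weinstein cobordism from $M_0\sqcup M_1'$ to $(M,\xi_k)$. By Lemma \ref{orbits} and Corollary \ref{choices}(1), both components satisfy the hypothesis of Lemma \ref{criterion}(1). So both invariants are at least $k$. \qed

\begin{remark}\label{twisted}
For $1\leq k<\infty$, the torsion of $\xi_k$ equals $k$ with any twisted coefficients. The curves counted in \eqref{DQ} lie over $N$, which is contained in the punctured homotopy sphere, a contractible subset of $M$. With spanning surfaces chosen in that subset, all these curves have homology class zero. So the upper bound holds over the group ring of $H_2(M;\Z)/\text{torsion}$. This ring is Noetherian, so the closedness argument at the end of Section \ref{upper} still applies. The lower bound holds because twisted torsion implies untwisted torsion of the same order. Finite fully twisted planar torsion obstructs weak fillings \cite{Zh}, so these $\xi_k$ are not weakly fillable.
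\end{remark}

\end{document}
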